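\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,braket,fullpage,hyperref}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{example}{Example}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{remark}{Remark}[section]

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cR}{\mathcal{R}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator*{\res}{res}
\DeclareMathOperator{\re}{Re}
\numberwithin{equation}{section}

\begin{document}
\title{Irregular conformal blocks and Jimbo--Miwa--Ueno $\tau$ functions}
\author{Claude}
\date{Autonomous unpublished manuscript}
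\maketitle

\begin{abstract}
We prove a Fourier expansion in irregular conformal blocks for the $\tau$ functions of Jimbo--Miwa--Ueno systems of any size, with any number of poles of any Poincar\'e ranks. The blocks are screening integrals continued to complex screening numbers. They are explicit sums over partitions, and the structure constants are products of Barnes functions. If there is an irregular pole and the simple poles have non-resonant residues of rank one, then the series is the complete large-time asymptotic expansion for an open set of solutions. We also prove the formal and the asymptotic expansion for every member of the first Painlev\'e hierarchy. The formulas of Nagoya and Nakagawa \cite{NN} for the fifth and fourth Painlev\'e equations are special cases.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Conformal blocks and $\tau$ functions}

Gamayun, Iorgov, and Lisovyy discovered in 2012 that the $\tau$ function of the sixth Painlev\'e equation is a Fourier series of Virasoro conformal blocks with $c=1$ \cite{GIL}. This Kyiv formula was proved in \cite{ILT,BS,GL}. It extends to Fuchsian $2\times2$ systems with any number of poles \cite{ILT,GL}, and to larger Fuchsian systems with semi-degenerate residues \cite{GavIL}.

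Much less is known about large times for systems with irregular singularities. In 2015, Nagoya introduced irregular vertex operators and used them to conjecture expansions at $t=\infty$ for the fifth and fourth Painlev\'e equations \cite{N15}. The first terms of similar expansions for the other equations were computed in \cite{BLMST}. In 2026, Nagoya and Nakagawa proved Nagoya's two conjectures, as identities of formal series, by degeneration from the sixth equation \cite{NN}. Cheng, Haghighat, and Senghaas \cite{CHS} then identified the rank $5/2$ block of \cite{PP,IILZ} with a Fourier coefficient of Iwaki's formal $\tau$ function of the first equation \cite{Iwaki}. For the second equation, the complete asymptotic expansions are stated as conjectures in \cite{ILTZ}.

The Painlev\'e equations are the smallest isomonodromic systems. Jimbo, Miwa, and Ueno (JMU) defined deformation equations and a $\tau$ function for linear systems of any size with any number of unramified poles \cite{JMU}. In that generality, topological recursion gives formal expansions in a Planck constant around a spectral curve \cite{EGMO}. For large times, Xu determined the leading behavior of the skew-Hermitian solutions of a system with a pole of order three \cite{Xu}. To our knowledge, no large-time Kyiv formula has been available for general JMU systems. We give one here.

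\subsection{Main results}

Consider an $N\times N$ system $Y'=A(z)Y$ whose leading exponential behavior is $e^{\lambda W(z)}$. Here $W$ is diagonal and $\lambda$ is large. We allow two kinds of singular points. The singular points $z_0=\infty,z_1,\dots,z_l$ of $W$ have arbitrary Poincar\'e ranks $r_k\geq0$. The \emph{edges} are additional simple poles $p$ whose residues have rank one and trace $\theta_p$. For $N=2$, any simple pole with non-scalar residue becomes an edge after a scalar gauge transformation.

Let $e_1,\dots,e_N$ be the diagonal matrix units, and put $(X,X')=\tr XX'$. A zero of $(e_a-e_b,W')$ with $a<b$ is called a \emph{saddle}, and we attach the root $e_a-e_b$ to it. To each edge we attach the roots $e_1-e_2,\dots,e_1-e_N$. This gives a list of pairs $(p_j,\alpha_j)$, $j=1,\dots,m$. For $\nu\in\C^m$ we set
\[
\alpha(\nu)=\sum_j\nu_j\alpha_j,\qquad |\nu|_p=\sum_{p_j=p}\nu_j,\qquad \cK=\{n\in\Z^m\mid\alpha(n)=0\}.
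\]
The irregular conformal block $\cF(\nu)$ has $\nu_j$ screening charges of type $\alpha_j$ at $p_j$. It is an elementary prefactor times the series \eqref{eq B} in $\lambda^{-1}$.

Our first result is the formal expansion.

\begin{theorem}\label{main 1}
Let $W$ be generic in the sense of Section \ref{subsec integrals}. Then
\begin{equation}\label{eq main}
\tau=\sum_{n\in\cK}\varepsilon(n)\,s^n\,C(\nu+n)\,\cF(\nu+n)\qquad(\nu\in\C^m,\ s\in(\C^*)^m)
\end{equation}
is the $\tau$ function of a formal solution of the JMU equations. Here $\varepsilon(n)$ is the sign \eqref{eq sign}, and
\begin{equation}\label{eq C}
C(\nu)=\prod_{j=1}^mG(1+\nu_j)\prod_{\text{edges }p}G(1+\theta_p+|\nu|_p),
\end{equation}
where $G$ is the Barnes function.
\end{theorem}

Every singularity type of \cite{JMU} occurs in this theorem. A simple pole that is not an edge has exponents of order $\lambda$, so in its presence \eqref{eq main} is a semiclassical expansion. If there is no such pole, all exponents can be kept fixed, and $\lambda\to+\infty$ describes a ray in the space of times. We call $W$ \emph{canonical} if
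\begin{equation}\label{eq canonical}
\re\sum_jn_j(\alpha_j,W(p_j))=0\qquad(n\in\cK).
\end{equation}
This generalizes the rays on which the Painlev\'e functions have trigonometric asymptotics. Our second result concerns true solutions.

\begin{theorem}\label{main 2}
Suppose that $z_0,\dots,z_l$ are irregular, $\theta_p\notin\Z$, $\cK\neq0$, and $W$ is generic and canonical. Fix all exponents of formal monodromy, so that $\nu$ ranges over an affine space. For $\nu$ in an open dense subset of this space and for every $s$, the series \eqref{eq main} is the complete asymptotic expansion, as $\lambda\to+\infty$, of the $\tau$ function of a true solution. These solutions form an open set among all solutions with the given exponents.

If $N=2$, or if there are no edges, this $\tau$ function is a convergent Fourier series on the whole universal covering of the space of times, and its coefficients are asymptotic to those of \eqref{eq main}.
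\end{theorem}

Canonical $W$ exist for all $N$, $l$, $r_k\geq1$ and any number of edges (Remark \ref{rem canonical}). Thus Theorem \ref{main 2} includes the unramified degenerate Garnier systems, and the systems of any size whose poles are all irregular. We do not compute the Stokes matrices in terms of $(\nu,s)$.

\subsection{The first Painlev\'e hierarchy}

Our third result treats ramified singularities of arbitrarily high rank. Iorgov, Iwaki, Lisovyy, and Zhuravlov asked whether the $\tau$ function of the $m$-th member of the first Painlev\'e hierarchy is described by a block of rank $m+3/2$ \cite[Section 1.7]{IILZ}. A Fourier expansion for these equations was proposed in \cite{KRSST} on the basis of eigenvalue tunneling and of computed examples.

\begin{theorem}\label{main 3}
For each $m\geq1$, let $\cF(\nu)$, $\nu\in\C^m$, be the $c=1$ block of rank $m+3/2$ defined in Section \ref{sec PI}. Then
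\begin{equation}\label{eq main PI}
\tau=\sum_{n\in\Z^m}s^n\prod_{j=1}^mG(1+\nu_j+n_j)\,\cF(\nu+n)
\end{equation}
is a formal $\tau$ function of the $m$-th member of the first Painlev\'e hierarchy. Along each canonical ray, it is the complete asymptotic expansion for a non-empty open set of solutions.
\end{theorem}

The proofs use no degeneration. When the $\nu_j$ are non-negative integers, the Barnes functions truncate the series, and we solve the linear system by screening integrals. After a normalization, the equations to be proved are polynomial in $\nu$ at each order in $\lambda$. They therefore hold for all $\nu$. The formal solution contains a full set of integration constants, and this allows us to correct it to a true solution.

Several ingredients come from earlier work. Continuation in the number of screening charges is used for vertex operators in \cite{N18,NN}. Sums over filling numbers go back to \cite{BDE}. For $N=2$, matrix integrals are related to isomonodromy in \cite{FIK,BEH} and to the Kyiv formula in \cite{MM,GG}. The integrals for general $N$ are of the type introduced in \cite{KMMMP}. Steps 2 and 3 of the proof of Theorem \ref{thm formal} adapt the Riemann--Hilbert argument of \cite{FIK} to them.

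Section 2 defines the blocks and compares them with those built from irregular vertex operators. Section 3 contains the proofs of Theorems \ref{main 1} and \ref{main 2}, and Section 4 that of Theorem \ref{main 3}. The passage from formal to true solutions is carried out in the Appendix.

\section{Irregular conformal blocks}

\subsection{Screening integrals}\label{subsec integrals}

Let $\cE\subset\C\setminus\{z_1,\dots,z_l\}$ be the finite set of edges. With diagonal matrices $t_{k,i}$ and $\Theta_k$, put
\begin{gather*}
W=\sum_{k=0}^lW_k,\qquad W_0=\sum_{i=1}^{r_0}t_{0,i}z^i,\qquad W_k=t_{k,0}\log(z-z_k)+\sum_{i=1}^{r_k}\frac{t_{k,i}}{(z-z_k)^i},\\
Q=\lambda W+\sum_{k=1}^l\Theta_k\log(z-z_k)+\sum_{p\in\cE}\theta_pe_1\log(z-p).
\end{gather*}
The \emph{times} are $z_1,\dots,z_l$, the edges, and the entries of the $t_{k,i}$ with $i\geq1$. We write $d$ for the exterior derivative in the times.

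We call $W$ \emph{generic} if the following conditions hold. For $a<b$, the function $(e_a-e_b,W')$ has a pole of exact order $r_k+1$ at $z_k$ ($k\geq1$) and is of exact order $z^{r_0-1}$ at infinity. Its zeros are simple, and they differ from the edges and from the zeros belonging to other pairs. Each pair then has
\[
\bar r=r_0-1+\sum_{k=1}^l(r_k+1)
\]
saddles, and $m=\binom N2\bar r+(N-1)|\cE|$. We work on a small polydisc of generic times, on which we fix all branches. Its ring of holomorphic functions is denoted by $\mathcal O$.

Write $\alpha_j=e_{a_j}-e_{b_j}$, and define
\[
\begin{array}{lllll}
\kappa_j=-(\alpha_j,W''(p_j)),&h_j=(\lambda\kappa_j)^{-1/2},&\theta_j=0,&V_j(y)=y^2/2&\text{at a saddle},\\[2pt]
\kappa_j=-(\alpha_j,W'(p_j)),&h_j=(\lambda\kappa_j)^{-1},&\theta_j=\theta_{p_j},&V_j(y)=y&\text{at an edge}.
\end{array}
\]
For $x=p_j+h_jy$ we have
\[
(\alpha_j,Q(x))=q_j+\theta_j\log(h_jy)-V_j(y)+S_j(y).
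\]
Here $q_j$ is independent of $y$, and $S_j=O(\lambda^{-1/2})$ has coefficients in $y\,\mathcal O[y]$. We define the formal integral $\int_jf(x)e^{(\alpha_j,Q(x))}dx$ by making this substitution, expanding $fe^{S_j}$ in $\lambda^{-1/2}$, and integrating each term. At a saddle we integrate over $y\in\mathbb R$ and divide by $\sqrt{2\pi}$. At an edge we integrate over $y>0$, assuming $\re\theta_p>0$; there $f$ may have a simple pole. For $f$ holomorphic at $p_j$, we have
\begin{equation}\label{eq parts}
\int_j\partial_x\bigl(fe^{(\alpha_j,Q)}\bigr)dx=0,\qquad d\int_jfe^{(\alpha_j,Q)}dx=\int_jd\bigl(fe^{(\alpha_j,Q)}\bigr)dx.
\end{equation}
The first identity holds term by term. The second follows from it, because differentiation at fixed $y$ and at fixed $x$ differ by a total derivative.

For $n\in\Z_{\geq0}^m$, take $n_j$ variables of type $j$, ordered by type. Write $\alpha_x=\alpha_j$ if $x$ has type $j$. Integrating each variable as above, we set
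\begin{equation}\label{eq In}
I_n[f]=\frac1{n_1!\cdots n_m!}\int f\prod_{x\text{ before }x'}(x-x')^{(\alpha_x,\alpha_{x'})}\prod_xe^{(\alpha_x,Q(x))}dx.
\end{equation}
This is a correlator of $N$ free bosons with screening operators, which commute with the $W$ algebra of $\mathfrak{gl}_N$ at central charge $N$ \cite{FKRW}. The points $z_k$ carry vectors of rank $r_k$, and the edges carry semi-degenerate fields. Such integrals are the usual free field form of conformal blocks \cite{DV,GT}.

\subsection{Complex screening numbers}

For $j<k$, put $p_{jk}=p_{kj}=p_j-p_k$ if $p_j\neq p_k$, and $p_{jk}=p_{kj}=h_j-h_k$ otherwise. Genericity gives $p_{jk}\neq0$. Define
\[
P(\nu)=\prod_jh_j^{\nu_j^2+\theta_j\nu_j}e^{\nu_jq_j}\prod_{j<k}p_{jk}^{(\alpha_j,\alpha_k)\nu_j\nu_k}.
\]
Let $f=\prod_xf_j(x)$, where $j$ is the type of $x$ and $f_j$ is holomorphic at $p_j$ with $f_j(p_j)=1$. To each $x=p_j+h_jy$ we associate a dual variable $v$. Put
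\begin{align*}
F(y)&=\prod_xf_j(x)e^{S_j(y)}\prod_{\substack{j<k\\p_j\neq p_k}}\prod_{x,x'}\Bigl(\frac{x-x'}{p_j-p_k}\Bigr)^{(\alpha_j,\alpha_k)},\\
F^*(v)&=\prod_{v\text{ at saddles}}e^{v^2/2}\ \prod_{p\in\cE}\prod_{v\text{ at }p}(1-v)^{-\theta_p-|n|_p}\prod_{\substack{j<k\\p_j=p_k}}\prod_{v,v'}\Bigl(1-\frac{\kappa_jv-\kappa_kv'}{\kappa_j-\kappa_k}\Bigr),
\end{align*}
where unprimed variables have type $j$ and primed variables have type $k$. The logarithms of $F$ and $F^*$ are series in the power sums of the $m$ groups of variables, with $n_j$ as the zeroth power sum. Hence we can expand
\[
F=\sum_\mu F_\mu(n)s_\mu(y),\qquad F^*=\sum_\mu F^*_\mu(n)s_\mu(v)
\]
with coefficients that are polynomial in $n$ and $\theta$ at each order in $\lambda$. Here $\mu=(\mu_1,\dots,\mu_m)$ is a tuple of partitions, and $s_\mu$ is the product of their Schur functions. Since $F_\mu=O(\lambda^{-|\mu|/6})$, the sum
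\begin{equation}\label{eq B}
B(\nu;f)=\sum_\mu F_\mu(\nu)F^*_\mu(\nu)\prod_{j=1}^m\prod_{(a,b)\in\mu_j}(\nu_j+b-a)
\end{equation}
is well defined for $\nu\in\C^m$. Odd powers of $\lambda^{-1/2}$ drop out, because $F^*$ is even in the saddle variables. Thus $B(\nu;f)\in1+\lambda^{-1}\mathcal O[\nu,\theta][[\lambda^{-1}]]$. Each coefficient is also polynomial in the Taylor coefficients of the $f_j$. We write $B(\nu)=B(\nu;1)$.

\begin{lemma}\label{lem polynomial}
For $n\in\Z_{\geq0}^m$ we have $I_n[f]=C(n)P(n)B(n;f)/C(0)$.
\end{lemma}

\begin{proof}
Let $\Delta$ denote the Vandermonde product. The factors in \eqref{eq In} that join variables at the same point are $\prod_j\Delta(x^{(j)})\prod_p\Delta(x^{(p)})$. Here $x^{(j)}$ consists of the variables of type $j$, and $x^{(p)}$ of all variables at the saddle or edge $p$. Integrating the Vandermonde determinant row by row gives
\begin{align*}
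\int\Delta(hy)\prod e^{-y^2/2+vy}\frac{dy}{\sqrt{2\pi}}&=\Delta(hv)\prod e^{v^2/2},\\
\int\Delta(hy)\prod y^{\theta_p}e^{-y+vy}dy&=\frac{G(1+\theta_p+|n|_p)}{G(1+\theta_p)}\,\Delta\Bigl(\frac h{1-v}\Bigr)\prod(1-v)^{-\theta_p-1},
\end{align*}
where $h=h_j$ for a variable of type $j$. The product of these transforms over all points equals the Barnes quotients times
\[
\prod_jh_j^{n_j(n_j-1)/2}\prod_{j<k,\ p_j=p_k}p_{jk}^{n_jn_k}\ \prod_j\Delta(v^{(j)})\ F^*(v).
\]
To insert the remaining factor $F(y)\prod_j\Delta(h_jy^{(j)})$, we replace $y$ by $\partial_v$ and put $v=0$. For one group of $n$ variables and partitions $\mu,\mu'$, the bialternant formula gives
\[
\frac1{n!}(\Delta s_\mu)(\partial_v)\,(\Delta s_{\mu'})(v)\Big|_{v=0}=\delta_{\mu\mu'}\,G(1+n)\prod_{(a,b)\in\mu}(n+b-a).
\]
Both sides vanish if $\mu$ has more than $n$ rows. Each variable also contributes $h_j^{1+\theta_j}e^{q_j}$, and the lemma follows.
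\end{proof}

\begin{definition}
The \emph{irregular conformal block} with screening numbers $\nu\in\C^m$ is
\[
\cF(\nu)=\tau_0\,P(\nu)\,B(\nu),
\]
where $\tau_0$ is the elementary $\tau$ function of the diagonal system $Y'=Q'Y$, defined by \eqref{eq omega} below.
\end{definition}

\begin{example}
Suppose that there are no edges. Put $\varphi_j=(\alpha_j,W)$ and
\[
w_j(x)=(\alpha_j,Q(x)-\lambda W(x))+\sum_{k\neq j}(\alpha_j,\alpha_k)\nu_k\log(x-p_k).
\]
With all derivatives taken at $p_j$, the coefficient of $\lambda^{-1}$ in $B(\nu)$ is
\[
\sum_j\left[\frac{(\varphi_j''')^2(4\nu_j^3+\nu_j)}{24\kappa_j^3}+\frac{\varphi_j''''(2\nu_j^3+\nu_j)+12\varphi_j'''w_j'\nu_j^2}{24\kappa_j^2}+\frac{(w_j')^2\nu_j+w_j''\nu_j^2}{2\kappa_j}\right].
\]
For $N=2$, $l=0$, $\varphi_j=x-x^3/3$, $p_{1,2}=\pm1$, and $\nu_{1,2}=\theta/2\pm\beta$, this equals $\beta(68\beta^2-9\theta^2+2)/48$. It agrees with the coefficient $\mathcal D_1$ for the second Painlev\'e equation in \cite{ILTZ}, where the expansion variable is $8\lambda$.
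\end{example}

\subsection{Irregular vertex operators}

We now compare $\cF$ with the blocks of \cite{N15,NN}, in the notation of \cite[Section 2]{NN}. Let $N=2$, $l=0$, and $r=r_0\in\{1,2\}$. The scalar part of $Q$ affects only $\tau_0$, and we discard it. We absorb $\lambda$ by scaling $z$, and write
\[
Q=\Bigl(\frac{z^r}{2r}+\sum_{j=1}^m\vartheta_j\log(z-p_j)\Bigr)(e_1-e_2),\qquad 2\vartheta_j=\theta_j,\qquad p_m=0.
\]
The point $p_m$ is an edge for $r=1$, and it is the only saddle for $r=2$. Put $\beta_i=\sum_{j>i}(\nu_j+\vartheta_j)$. Let $\Lambda^{(i)}=(\beta_i,1/4)$ for $r=1$, and $\Lambda^{(i)}=(\beta_i,0,1/4)$ for $r=2$.

\begin{proposition}\label{prop vertex}
Up to a factor independent of the $p_j$, the expansion of $\cF(\nu)$ for $|p_1|\gg\dots\gg|p_{m-1}|\gg1$ equals
\[
\bra{\Lambda^{(0)}}\Phi^{\vartheta_1^2,*}_{\Lambda^{(0)},\Lambda^{(1)}}(p_1)\cdots\Phi^{\vartheta_{m-1}^2,*}_{\Lambda^{(m-2)},\Lambda^{(m-1)}}(p_{m-1})\cdot\ket{\vartheta_m^2},
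\]
where the last vector is the vacuum if $r=2$.
\end{proposition}

\begin{proof}
First let $\nu\in\Z_{\geq0}^m$. By the dual form of \cite[Proposition 2.2]{NN}, the exponential field at $p_j$ with $\nu_j$ screening currents, expanded at the endpoint $p_j$, is a constant multiple of the $j$-th vertex operator. Integration over the variables at the origin defines a linear form on the last Fock space. By \eqref{eq parts}, this form is annihilated by $L_0-\vartheta_m^2$ and $L_k$ ($k\geq1$) if $r=1$, and by $L_k$ ($k\geq-1$) if $r=2$. These conditions determine the pairing up to a scalar. Wick's theorem now turns the composition into a multiple of $\tau_0I_\nu[1]$.

Divide both sides by their leading terms. The remaining coefficients, and the exponents in the leading terms, are polynomial in $\nu$ and $\vartheta$. This follows from \eqref{eq B} on one side and from \cite[Theorem 2.1]{NN} on the other. Hence the identity holds in general.
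\end{proof}

The case $r=m=2$ is also obtained in \cite{CHS}.

\section{Expansion of isomonodromic $\tau$ functions}

\subsection{Deformation equations and $\tau$ functions}

We recall the definitions of \cite{JMU}. Let $A(z)$ be a rational matrix with poles at the $z_k$ and simple poles at the edges. The residue $A_p$ at an edge has rank at most one and trace $\theta_p$. At $z_k$, the system $Y'=AY$ is required to have a formal solution $Y_ke^{T_k}$, where $Y_k$ is an invertible power series in the local coordinate, $Y_0=1+O(z^{-1})$, and
\[
T_0=\lambda W_0+\Theta_0\log z,\qquad T_k=\lambda W_k+\Theta_k\log(z-z_k)\quad(k\geq1).
\]
Let $[\,\cdot\,]_k$ be the principal part at $z_k$; for $k=0$ it is the polynomial part. The JMU equations are
\begin{equation}\label{eq JMU}
dA=\Omega'+[\Omega,A],\qquad\Omega=\sum_{k=0}^l\bigl[Y_k\,dT_k\,Y_k^{-1}\bigr]_k-\sum_{p\in\cE}\frac{A_p\,dp}{z-p}.
\end{equation}
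They are completely integrable and preserve the exponents. The $\tau$ function is defined by $d\log\tau=\omega$, where
\begin{equation}\label{eq omega}
\omega=-\sum_{k=0}^l\res_{z=z_k}\tr\bigl(Y_k^{-1}Y_k'\,dT_k\bigr)+\frac12\sum_{p\in\cE}\Bigl(\res_{z=p}\tr A^2\Bigr)dp.
\end{equation}

\subsection{Formal expansion}

Let $\gamma_1,\dots,\gamma_N$ be anticommuting symbols with $\gamma_a^2=1$. Put
\begin{equation}\label{eq sign}
\varepsilon(n)=\varepsilon_1^{n_1}\cdots\varepsilon_m^{n_m},\qquad\varepsilon_j=\gamma_{b_j}\gamma_{a_j}.
\end{equation}
Then $\varepsilon_j^2=-1$ and $\varepsilon_j\varepsilon_k=(-1)^{(\alpha_j,\alpha_k)}\varepsilon_k\varepsilon_j$. If $\alpha(n)=e_a-e_b$, then $\gamma_a\gamma_b\varepsilon(n)=\pm1$. In particular, $\varepsilon(n)=\pm1$ on $\cK$.

We next give \eqref{eq main} a precise meaning. Set
\[
\xi_j=s_j\,\Gamma(1+\nu_j)\,\Gamma(1+\theta_j+|\nu|_{p_j})\,h_j^{2\nu_j+\theta_j}e^{q_j}\prod_{k\neq j}p_{jk}^{(\alpha_j,\alpha_k)\nu_k},
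\]
where the second Gamma factor is omitted at a saddle. For every $n\in\Z$, the quotient $G(1+x+n)/(G(1+x)\Gamma(1+x)^n)$ is a polynomial in $x$. It equals $1$ for $n=0,1$ and $x$ for $n=-1$. Therefore
\begin{equation}\label{eq zeta}
\zeta_n:=s^n\frac{C(\nu+n)P(\nu+n)}{C(\nu)P(\nu)}=c_n\,\xi^n\prod_jh_j^{n_j^2}\prod_{j<k}p_{jk}^{(\alpha_j,\alpha_k)n_jn_k},\qquad c_n\in\C[\nu,\theta].
\end{equation}
At fixed $\xi$, this is proportional to $\lambda^{-\|n\|^2/2}$, where
\[
\|n\|^2=\sum_jn_j^2+\sum_{p\in\cE}|n|_p^2.
\]
We regard the $\xi_j$ as indeterminates and work in the ring
\[
\cR=\mathcal O[\nu,\theta][\xi_1^{\pm1},\dots,\xi_m^{\pm1}]((\lambda^{-1/2})).
\]
The derivative $d$ acts on $\cR$, because $d\log\xi_j$ is affine in $\nu$, $\theta$, and $\lambda$. The series \eqref{eq main} is
\[
\tau=\tau_0\,C(\nu)P(\nu)\,D,\qquad D=\sum_{n\in\cK}\varepsilon(n)\zeta_nB(\nu+n)=1+O(\lambda^{-1})\in\cR.
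\]
When $C(\nu)=0$, we drop this constant and use $\xi$ in place of $s$.

Let $f_{b,z}$ be the insertion with $f_j(x)=\bigl((z-x)/(z-p_j)\bigr)^{(e_b,\alpha_j)}$. Define matrices $R$ and $Y$ by
\begin{gather}
R_{ab}(z)=\frac1D\sum_{\alpha(n)=e_a-e_b}\gamma_a\gamma_b\,\varepsilon(n)\,\zeta_n\,B(\nu+n;f_{b,z})\prod_j(z-p_j)^{n_j(e_b,\alpha_j)},\label{eq R}\\
Y(z)=R(z)\prod_j(z-p_j)^{\nu_j\alpha_j}\,e^{Q(z)}.\nonumber
\end{gather}
The following is the precise form of Theorem \ref{main 1}.

\begin{theorem}\label{thm formal}
The matrices $A=Y'Y^{-1}$ and $\Omega=dY\,Y^{-1}$ are rational in $z$ with coefficients in $\cR$. They solve \eqref{eq JMU} with
\begin{equation}\label{eq Theta0}
\Theta_0=\sum_{k=1}^l(\lambda t_{k,0}+\Theta_k)+\sum_{p\in\cE}\theta_pe_1+\alpha(\nu),
\end{equation}
and $\omega=d\log\bigl(\tau_0P(\nu)D\bigr)$.
\end{theorem}

\begin{proof}
Regularity and growth in $z$ are understood for each coefficient of $\xi^n\lambda^{-k/2}$ separately.

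\medskip
\noindent\textbf{Step 1. Reduction to integer screening numbers.}
We have $R=1+O(\lambda^{-1/2})$, and the coefficients of $R$ are rational in $z$ with poles only at the $p_j$. Also $R=1+O(z^{-1})$, since the last product in \eqref{eq R} has degree $\delta_{ab}-1$. Hence $Y=Y_ke^{T_k}$ at each $z_k$, where $Y_k$ is $R$ times a diagonal factor that is holomorphic at $z_k$. Only logarithmic derivatives of this factor enter $A$, $\Omega$, and $\omega$. It follows that $\Omega$ has the required principal parts at the $z_k$. The identity $dA=\Omega'+[\Omega,A]$ is automatic. By Liouville's theorem, it remains to prove the following.
\begin{itemize}
\item[(a)] $\det R=1$, and $A$ and $\Omega$ are regular at the saddles.
\item[(b)] At an edge $p$, the form $\Omega+A\,dp$ is regular. The pole of $A$ is simple, and its residue has trace $\theta_p$ and vanishing $2\times2$ minors.
\item[(c)] $\omega=d\log(\tau_0P(\nu)D)$.
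\end{itemize}
Each statement says that certain polynomials in $(\nu,\theta)$ vanish. We may therefore assume that $\nu\in(4\Z_{\geq0})^m$ and $\re\theta_p>0$.

Now $\varepsilon(\nu+n)=\varepsilon(n)$, and $C(\nu+n)=0$ unless $\nu+n\in\Z_{\geq0}^m$. Put
\[
\langle f\rangle_\beta=\sum_{n\in\Z_{\geq0}^m,\ \alpha(n)=\beta}\varepsilon(n)s^nI_n[f].
\]
This sum is finite, since all $\alpha_j$ are positive roots. The factor $s_jh_j^{\theta_j}e^{q_j}$ is a monomial in $\xi_j$ and $\lambda^{1/2}$ times a unit of $\mathcal O$, so all series below have coefficients in the specialization of $\cR$. Set $\beta=\alpha(\nu)$ and $\widehat Y=Ye^{-Q}$. By Lemma \ref{lem polynomial},
\[
Z:=\langle1\rangle_\beta=s^\nu C(\nu)P(\nu)D/C(0)
\]
is invertible, and
\begin{equation}\label{eq Heine}
\widehat Y_{ab}(z)=Z^{-1}\gamma_a\gamma_b\Bigl\langle\prod_x(z-x)^{(e_b,\alpha_x)}\Bigr\rangle_{\beta+e_a-e_b}.
\end{equation}

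\medskip
\noindent\textbf{Step 2. Local factorization.}
Fix a saddle or an edge $p$. In this step and the next, $j$ runs over the indices with $p_j=p$. Let $E_j$ be the matrix unit in position $(a_j,b_j)$. These indices share the same $a_j$, so all products $E_jE_k$ vanish. Moreover, column $a_j$ of $\widehat Y$ is regular at $p$.

Near $p$, the integrand in \eqref{eq Heine} has only simple poles in $z$. They lie at the variables $x$ of the type $j$ with $b_j=b$. By the commutation rule for the $\varepsilon_j$, the product of $\varepsilon(n)$ and $\prod(x-x')^{(\alpha_x,\alpha_{x'})}$ is unchanged if the variables and their factors $\varepsilon_j$ are reordered together. So we may place $x$ first. Since
\[
\gamma_{b_j}\varepsilon_j=\gamma_{a_j},\qquad e_{b_j}+\alpha_j=e_{a_j},
\]
the residue at $z=x$ is $e^{(\alpha_j,Q(x))}$ times the integrand of $\widehat Y_{aa_j}(x)$ in the other variables. Once these polar parts are subtracted, the rational factor of the integrand is jointly holomorphic near $z=p$ and the base point of the integration. Its formal integral is then regular at $p$. Summing over the $n_j$ choices of $x$, we find that
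\[
\widehat Y(z)-\sum_js_j\int_j\frac{\widehat Y(x)E_j}{z-x}\,e^{(\alpha_j,Q(x))}dx
\]
is regular at $p$. Put
\[
X(z)=\sum_j\chi_j(z)E_j,\qquad\chi_j(z)=s_j\int_j\frac{e^{(\alpha_j,Q(x))}}{z-x}\,dx.
\]
The quotient $(\widehat Y(z)-\widehat Y(x))E_j/(z-x)$ is regular. Hence $H=\widehat Y(1-X)$ is regular at $p$, and
\begin{equation}\label{eq local}
Y=H\,(1+X)\,e^Q.
\end{equation}
In particular, $\det R=\det H$ has no finite poles. It tends to $1$ at infinity, so it equals $1$. Thus $H^{-1}$ is also regular.

\medskip
\noindent\textbf{Step 3. The deformation equations.}
Let $\nabla$ be $\partial_z$ or $d$. From \eqref{eq local} and \eqref{eq parts} we obtain
\begin{gather*}
\nabla Y\,Y^{-1}=\nabla H\,H^{-1}+H\Bigl(\nabla Q+\sum_j\psi_jE_j\Bigr)H^{-1},\\
\psi_j=\nabla\chi_j-(\alpha_j,\nabla Q)\chi_j=s_j\int_j\frac{\bigl(\alpha_j,(\nabla Q)(x)-(\nabla Q)(z)\bigr)}{z-x}\,e^{(\alpha_j,Q(x))}dx.
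\end{gather*}
If $\nabla Q$ is regular at $p$, then so is $\nabla Y\,Y^{-1}$. This proves (a). At an edge, the same argument applies to $\nabla=d+dp\,\partial_z$. For $\nabla=\partial_z$, each $\psi_j$ has at most a simple pole there. Hence $A_p$ is conjugate to $\theta_pe_1$ plus a combination of the $E_j$. This matrix is zero outside its first row, which proves (b).

\medskip
\noindent\textbf{Step 4. The $\tau$ function.}
For $w$ different from all $p_j$, define
\[
K_{ab}(w,z)=Z^{-1}\gamma_a\gamma_b\,(w-z)^{1-\delta_{ab}}\Bigl\langle\prod_x\frac{(z-x)^{(e_b,\alpha_x)}}{(w-x)^{(e_a,\alpha_x)}}\Bigr\rangle_{\beta+e_a-e_b}.
\]
The residue computation of Step 2 applies to $K$, because $1-\delta_{ab_j}-(e_a,\alpha_j)=1-\delta_{aa_j}$. Hence $K(1-X)$ is regular at each $p$, and $K(w,z)\widehat Y(z)^{-1}$ has no finite poles in $z$. This product is bounded at infinity, since $Kz^{-\beta}$ is bounded and $\widehat Yz^{-\beta}\to1$. As $K(w,w)=1$, we conclude that $K(w,z)=\widehat Y(w)^{-1}\widehat Y(z)$.

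Introduce the diagonal matrix
\[
J(z)=Q'(z)+\sum_x\frac{\alpha_x}{z-x}.
\]
We have shown that the diagonal part of $Y(w)^{-1}Y(z)$ is $Z^{-1}\langle\exp\int_w^zJ\rangle_\beta$. Differentiate once and twice at $z=w$. Using $\tr Y^{-1}Y''=\tr(A'+A^2)$ and $\tr A=\tr J$, we get
\[
\operatorname{diag}(Y^{-1}Y')=Z^{-1}\langle J\rangle_\beta,\qquad\tr A^2=Z^{-1}\langle\tr J^2\rangle_\beta.
\]
We substitute these formulas in \eqref{eq omega}, noting that $\operatorname{diag}(Y_k^{-1}Y_k')=\operatorname{diag}(Y^{-1}Y')-T_k'$.

The terms that contain no integration variable give $d\log\tau_0$. Here the summand $\alpha(\nu)/z$ of $T_0'$ does not contribute, because $dW_0$ has no constant term. At $z_k$, each variable $x$ contributes
\[
-\res_{z=z_k}\frac{(\alpha_x,dT_k(z))}{z-x}=(\alpha_x,dT_k(x)).
\]
At an edge $p$, the integrand is expanded for $|x-p|\ll|z-p|$. We must therefore add the residues of $\frac12\tr J^2$ at $z=p$ and at the variables attached to $p$. In the residue at $z=p$, each $x$ contributes $\theta_p(e_1,\alpha_x)/(p-x)=(\alpha_x,\partial_pQ(x))$. The residue at $z=x$ is
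\[
(\alpha_x,Q'(x))+\sum_{x'\neq x}\frac{(\alpha_x,\alpha_{x'})}{x-x'}.
\]
This is the logarithmic $x$-derivative of the integrand of $I_n[1]$, so its integral vanishes by \eqref{eq parts}. Altogether,
\[
\omega=d\log\tau_0+Z^{-1}\Bigl\langle\sum_x(\alpha_x,dQ(x))\Bigr\rangle_\beta=d\log(\tau_0Z),
\]
which is (c).
\end{proof}

\begin{example}
In the setting of Proposition \ref{prop vertex}, Theorem \ref{thm formal} expands the $\tau$ functions of two series of degenerate Garnier systems in the multipoint blocks of \cite{N15}. For $m=2$, the lattice is $\{(n,-n)\}$ and $\varepsilon=1$. Apply
\[
\frac{G(1+\nu_1+n)}{G(1-\nu_1-n)}=(-1)^{n(n+1)/2}\Bigl(\frac\pi{\sin\pi\nu_1}\Bigr)^n\frac{G(1+\nu_1)}{G(1-\nu_1)}
\]
and rescale $s$. For $r=1$, we obtain the four Barnes functions and the sign in \cite[Theorem 1.3]{NN}. For $r=2$, the sign is cancelled by $h_2^{n^2}$, where $h_2^2=-1$, and we obtain the three Barnes functions in \cite[Theorem 1.4]{NN}.
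\end{example}

\subsection{Asymptotic expansion at $\lambda=\infty$}

From now on, $r_k\geq1$ and $t_{k,0}=0$ for all $k$, and $\theta_p\notin\Z$. We also assume $\cK\neq0$, since otherwise \eqref{eq main} has a single term. Then every $\alpha_j$ is a linear combination of roots attached to other points, and the $\alpha_j$ span the traceless diagonal matrices.

We fix $W$ and move along the ray $\lambda W$, $\lambda>0$. Our series depend on $\lambda$ and the $t_{k,i}$ only through their products, so Theorem \ref{thm formal} applies to $\partial_\lambda$. Along the ray,
\begin{equation}\label{eq xi ray}
\xi_j=\sigma_j\lambda^{-\rho_j}e^{\lambda(\alpha_j,W(p_j))},\qquad\rho_j=\begin{cases}\nu_j&\text{at a saddle},\\\nu_j+|\nu|_{p_j}+\theta_j&\text{at an edge},\end{cases}
\end{equation}
where $\sigma_j/s_j$ is independent of $\lambda$ and $s$. Fix a value of $\Theta_0$ of the form \eqref{eq Theta0}, and let $\cA$ be the affine space of all $\nu$ that give this value. We discard the hyperplanes of $\cA$ on which some $\nu_j$ or $\theta_p+|\nu|_p$ is an integer.

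\begin{theorem}\label{thm analytic}
Let $W$ be generic and canonical. There is an open dense set $\cA^\circ\subset\cA$ with the following properties.
\begin{itemize}
\item[(i)] For $(\nu,s)\in\cA^\circ\times(\C^*)^m$, there is a solution of \eqref{eq JMU} that is asymptotic to the formal solution as $\lambda\to+\infty$. With a suitable normalization, $\tau/(\tau_0C(\nu)P(\nu))$ differs from a sufficiently long partial sum of $D$ by $O(\lambda^{-M})$, for any given $M$. The estimate is locally uniform in $(\nu,s)$.
\item[(ii)] These solutions form an open set among the solutions with exponents $\Theta_0,\dots,\Theta_l,\theta_p$.
\item[(iii)] If $N=2$ or $\cE=\emptyset$, then
\[
\tau=\sum_{n\in\cK}\varepsilon(n)s^nC(\nu+n)\,\cF_n,
\]
where the $\cF_n$ are holomorphic on the universal covering of the space of times and do not depend on $s$. The series converges locally uniformly, and $\cF_n$ is asymptotic to $\cF(\nu+n)$ along the ray.
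\end{itemize}
\end{theorem}

\begin{proof}
\noindent\textbf{Step 1. Coordinates.}
Let $g_k=g_k^-g_k^+$ be the product of a lower and an upper unipotent matrix. For $k\geq1$, their entries are polynomials in $z-z_k$ of degree at most $r_k$. For $k=0$, their off-diagonal entries are combinations of $z^{-1},\dots,z^{1-r_0}$. At each edge, put
\[
A_p=(1,\ell_2,\dots,\ell_N)^{\mathsf T}\Bigl(\theta_p-\sum_b\pi_b\ell_b,\ \pi_2,\dots,\pi_N\Bigr).
\]
The coefficients of the $g_k^\pm$, together with all $\ell_b$ and $\pi_b$, form a vector $u\in\C^{2m}$. The formula
\[
A=\bigl[g_0\,\lambda W_0'\,g_0^{-1}\bigr]_0+\sum_{k=1}^l\bigl[g_kT_k'g_k^{-1}\bigr]_k+\sum_{p\in\cE}\frac{A_p}{z-p}
\]
defines an open chart on the space of our systems, with $\Theta_0$ left free. The $g_k^\pm$ are the truncated unipotent Gauss factors of $Y_k$.

The recursion that computes $Y_k$ from $g_k$ and $A$ divides only by integers and by differences of entries of $\lambda t_{k,r_k}$. Hence $\Theta_0$, $\omega(\partial_\lambda)$, and the coefficients of $Y_k$ and of $\Omega_\lambda=\Omega(\partial_\lambda)$ are polynomial in $u$ and $\lambda^{\pm1}$. Up to a right diagonal factor in $Y_k$, the deformation equations give
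\[
\partial_\lambda Y_k=M_kY_k,\qquad M_k=\Omega_\lambda-Y_kW_kY_k^{-1},\qquad\partial_\lambda A_p=[\Omega_\lambda(p),A_p].
\]
The triangular parts of $(g_k^-)^{-1}M_kg_k^-$ determine $\partial_\lambda g_k^\pm$ without division. The last equation gives a Riccati system for the $\ell_b$ and polynomial equations for $\pi_b=(A_p)_{1b}$. Thus $\partial_\lambda u$ is polynomial in $u$ and $\lambda^{\pm1}$.

\medskip
\noindent\textbf{Step 2. The Jacobian of the formal solution.}
Let $\hat u$ be the coordinates of the formal solution. Its $g_k^\pm$ are the truncated Gauss factors of $R$. The terms with $\|n\|^2\leq1$ in \eqref{eq R} give
\begin{equation}\label{eq R1}
R=1+\sum_{\text{saddles}}h_j\,\frac{\xi_jE_j+\nu_j\xi_j^{-1}E_j^{\mathsf T}}{z-p_j}+O(\lambda^{-1}).
\end{equation}
Each off-diagonal entry of this sum has $\bar r$ simple poles. To leading order, $\hat u$ records $\bar r$ Taylor coefficients of that entry at $z_0,\dots,z_l$. These coefficients determine the residues. Indeed, if they all vanish, the numerator of the entry has degree at most $\bar r-r_0$ and has $\bar r-r_0+1$ zeros.

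Let $R_2$ be the coefficient of $\lambda^{-1}$ in $R$. The displayed terms of \eqref{eq R1} are regular at an edge $p$, so
\[
A_p=\theta_pe_1+\sum_{p_j=p}\nu_j\alpha_j+\res_{z=p}[R_2,W']+O(\lambda^{-1/2}).
\]
By \eqref{eq R}, the $(1,b_j)$ entry of $R_2$ has polar part $\xi_j/(\kappa_j(z-p))$ at $p$. The $(1,b_j)$ and $(b_j,b_j)$ entries of $A_p$ now give
\[
\pi_{b_j}=\xi_j+O(\lambda^{-1/2}),\qquad\ell_{b_j}=-\nu_j/\xi_j+O(\lambda^{-1/2}).
\]
The map $(\nu_j,\log\xi_j)\mapsto(\xi_j,\nu_j/\xi_j)$ has Jacobian $-1$. Consequently,
\begin{equation}\label{eq Jacobian}
\det\frac{\partial\hat u}{\partial(\nu,\log\xi)}=\lambda^{-\binom N2\bar r}\bigl(c+O(\lambda^{-1/2})\bigr),\qquad c\in\C^*.
\end{equation}

\medskip
\noindent\textbf{Step 3. True solutions.}
By \eqref{eq canonical}, there is a real diagonal matrix $\Xi$ with $\re(\alpha_j,W(p_j))=(\alpha_j,\Xi)$ for all $j$. The entry $R_{ab}$ contains only monomials $\xi^n$ with $\alpha(n)=e_a-e_b$. Hence conjugation by $e^{-\lambda\Xi}$ replaces $(\alpha_j,W(p_j))$ in \eqref{eq xi ray} by a purely imaginary number. The equations are invariant under constant diagonal conjugation, so this operation only adds a linear term to $\partial_\lambda u$.

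We check the hypotheses of Lemma \ref{lem appendix}. By \eqref{eq zeta}, the series $D$ and the Taylor coefficients of $DR$ at the $z_k$ belong to $\cG$. Since $\det R=1$, so do the entries of $D^NA_p$. The denominators in $\hat u$ are $D$, the leading principal minors of $DR(z_k)$, and the $D^N\pi_b$. They are homogeneous, and their lowest terms in $\lambda^{-1/2}$ do not depend on $\nu$. They are therefore admissible. By \eqref{eq Jacobian}, the same holds for the numerator of the Jacobian.

The lemma gives a true solution $u$ asymptotic to $\hat u$. Since $\omega(\partial_\lambda)$ is polynomial in $u$ and invariant under diagonal conjugation, it differs from the logarithmic derivative of a long truncation of \eqref{eq main} by an arbitrarily high power of $\lambda^{-1}$. Integration from infinity proves (i), and shows that the normalized $\tau$ is holomorphic in $(\nu,s)$.

The polynomial $\Theta_0(u,\lambda)$ is constant along true solutions and equals \eqref{eq Theta0} at $\hat u$. So our solutions have the prescribed exponent. Its derivatives along the vectors $\partial\hat u/\partial\nu_j$ are the $\alpha_j$, and its trace is fixed. Thus, for large $\lambda$, its level set is smooth at $u$, of dimension $2m-N+1=\dim\cA+m$. The map $(\nu,s)\mapsto u$ is an immersion into this level set, and hence is open. This proves (ii).

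\medskip
\noindent\textbf{Step 4. Convergence.}
Under the hypothesis of (iii), the exponents at each simple pole are distinct modulo $\Z$. Miwa's theorem \cite{Miwa,Palmer} then states that $\tau$ extends holomorphically to the universal covering of the space of times. In that space one requires only that the poles be distinct and that each $t_{k,r_k}$ have distinct entries. For $s$ in any relatively compact open set, $\tau$ is jointly holomorphic in $s$ and the times near a distant point of the ray. By Hartogs' lemma it is jointly holomorphic everywhere. It therefore has a convergent Laurent expansion in $s\in(\C^*)^m$.

For diagonal $\Xi$, replacing $s_j$ by $s_je^{(\alpha_j,\Xi)}$ conjugates the formal solution by $e^\Xi$. By uniqueness it conjugates the true solution as well, and it leaves $\tau$ unchanged. Hence only exponents $n\in\cK$ occur. Integrating the estimate in (i) over a torus in $s$ gives the asymptotics of each coefficient.
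\end{proof}

\begin{remark}\label{rem canonical}
Generic canonical $W$ can be constructed as follows. Take real $z_k$ and real edges. Choose real polynomials $f_k$ of degree $r_k$ without constant term, whose critical points are real and simple, and such that $f_k'(0)f_0'(z_k)>0$ for $k\geq1$. Put $f=f_0(z)+\sum_{k\geq1}f_k(\delta/(z-z_k))$ with $\delta>0$ small. Then $f'$ has $r_0-1$ real zeros near those of $f_0'$. It also has $r_k-1$ real zeros at distance of order $\delta$ from $z_k$, and two at distance of order $\delta^{1/2}$. These are all of its $\bar r$ zeros. Hence $W=\sqrt{-1}\sum_a(af+\eta_az)e_a$ is generic and canonical for small generic real $\eta_a$.
\end{remark}

\section{Expansion for the first Painlev\'e hierarchy}\label{sec PI}

\subsection{The hierarchy and its $\tau$ functions}

Let $t=(t_1,t_3,\dots)$ be the KdV times. For odd $k>0$, put $a_k=\partial_k=\partial/\partial t_k$ and $a_{-k}=kt_k$. The operators
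\[
L_n=\frac14\sum_{k\text{ odd}}:a_ka_{2n-k}:+\frac{\delta_{n,0}}{16}
\]
represent the Virasoro algebra with $c=1$. For a KdV $\tau$ function, $\partial_k\partial_l\log\tau$ is a universal differential polynomial $P_{k,l}[v]$ in $v=\partial_1^2\log\tau$. Differentiating $L_{-1}\tau/\tau=0$ gives
\begin{equation}\label{eq string}
t_1+\sum_{l\geq3}l\,t_lP_{1,l-2}[v]=0,\qquad(k+2)\,\partial_k\log\tau=-\sum_{l\geq3}l\,t_lP_{k+2,l-2}[v].
\end{equation}
Let $t_{2m+3}\neq0$ and $t_l=0$ for $l>2m+3$. The first equation is then an equation of order $2m$ in $t_1$. Together with the KdV flows, which preserve it, it forms the $m$-th member of the first Painlev\'e hierarchy; see, for example, \cite{Takasaki}. The second equation defines the $\tau$ function of a solution.

We use two known facts. The first is the Kontsevich--Witten theorem \cite{Kontsevich,DVV}. There is a series $\tau_{\mathrm K}=t_3^{-1/24}\exp\sum_{g\geq0}F_g$ that satisfies the Hirota equations of KdV and $L_n\tau_{\mathrm K}=0$ for $n\geq-1$. Here $F_g$ is a sum of monomials of degree $2-2g$ in $t_3^{\pm1},t_1,t_5,t_7,\dots$, finitely many for each power of $t_1$. Moreover, $F_0=O(t_1^3)$ and $F_1=O(t_1)$.

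The second fact concerns the operator
\[
\mathcal V(x)=\exp\Bigl(2\sum_kt_kx^k\Bigr)\exp\Bigl(-2\sum_k\frac{x^{-k}}k\partial_k\Bigr).
\]
For any constant $c$, the operator $1+c\,\mathcal V(x)$ preserves the Hirota equations \cite{MJD}. Also, the relation $[a_k,\mathcal V(x)]=2x^k\mathcal V(x)$ gives
\begin{equation}\label{eq screening}
x^{-1}[L_n,\mathcal V(x)]=\tfrac12\partial_x\bigl(x^{2n}\mathcal V(x)\bigr).
\end{equation}

\subsection{Blocks of half-integer rank}

Put $t_k=\lambda T_k+\tilde t_k$, with constants $T_k$ that vanish unless $3\leq k\leq2m+3$. Let $\varphi(x)=2\sum T_kx^k$. We assume that $x^{-2}\varphi'(x)$ has $2m$ distinct zeros $\pm p_1,\dots,\pm p_m$, so that $T_3\neq0$. The ray $t=\lambda T$ is called \emph{canonical} if $\re\varphi(p_j)=0$ for all $j$. This holds, for instance, if the $p_j$ are real and the $T_k$ are purely imaginary.

By the properties of $F_g$, we have $(\lambda T_3)^{1/24}\tau_{\mathrm K}\in1+\lambda^{-1}\C[\tilde t\,][[\lambda^{-1}]]$. Furthermore,
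\[
\prod_x\mathcal V(x)\,\tau_{\mathrm K}=\prod_{x\text{ before }x'}\Bigl(\frac{x-x'}{x+x'}\Bigr)^2\prod_xe^{2\sum t_kx^k}\ \tau_{\mathrm K}\Bigl(t_k-\frac2k\sum_xx^{-k}\Bigr).
\]
We integrate $n_j$ variables at the saddle $p_j$, with $h_j=(-\lambda\varphi''(p_j))^{-1/2}$. At each order in $\lambda$, the last factor is a polynomial in the $n_j$ and in the power sums of the variables $y$. The proof of Lemma \ref{lem polynomial} therefore gives
\begin{gather}
\frac1{n_1!\cdots n_m!}\int\prod_x\frac{\mathcal V(x)\,dx}{2x}\ \tau_{\mathrm K}=\prod_jG(1+n_j)\ \cF(n),\label{eq PI integral}\\
\cF(\nu)=(\lambda T_3)^{-1/24}\prod_j\Bigl(\frac{h_j}{2p_j}\Bigr)^{\nu_j^2}e^{2\nu_j\sum t_kp_j^k}\prod_{j<k}\Bigl(\frac{p_j-p_k}{p_j+p_k}\Bigr)^{2\nu_j\nu_k}B(\nu).\nonumber
\end{gather}
Here $B(\nu)=1+O(\lambda^{-1})$. Its coefficients are polynomial in $\nu$ and in any finite set of the $\tilde t_k$, the others being set to zero. This defines $\cF(\nu)$ for $\nu\in\C^m$.

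By \eqref{eq screening} and \eqref{eq parts}, we have
\begin{equation}\label{eq vacuum}
L_n\cF(\nu)=0\qquad(n\geq-1)
\end{equation}
for $\nu\in\Z_{\geq0}^m$. After division by the prefactor this is a polynomial condition, so it holds for all $\nu$. Thus $\cF(\nu)$ is a vacuum vector. Evaluation at $t=\lambda T$ is a left eigenvector of $L_{-n}$ for $n\geq m+2$. Its eigenvalue is non-zero for $n=2m+3$ and zero for larger $n$. It is therefore a dual irregular vector of rank $m+3/2$, and $\cF(\nu)|_{\tilde t=0}$ is its pairing with the vacuum.

\begin{example}
For $m=1$ and $(T_3,T_5)=(5,-3)$, we have $p_1=1$ and $\varphi(p_1)=4$. At $\tilde t=0$ one finds
\[
B(\nu)=1+\frac{\nu(94\nu^2+17)}{480\lambda}+O(\lambda^{-2}),
\]
in agreement with the expansion for the first Painlev\'e equation in \cite{BLMST}.
\end{example}

\subsection{Expansion of the $\tau$ functions}

\begin{proof}[Proof of Theorem \ref{main 3}]
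Normalize \eqref{eq main PI} as in \eqref{eq zeta}. It becomes the exponential of a linear function of $\tilde t$ times
\[
D=1+\sum_j\frac{h_j}{2p_j}\Bigl(\xi_j+\frac{\nu_j}{\xi_j}\Bigr)+O(\lambda^{-1}),\qquad\partial_k\xi_j=2p_j^k\xi_j.
\]
The coefficients of $D$ are polynomial in $\nu$, and $\xi^n$ comes with the factor $\lambda^{-\sum n_j^2/2}$. It suffices, therefore, to check the Hirota equations for $\nu\in\Z_{\geq0}^m$.

For such $\nu$, the series $s^\nu\tau$ is the generating function of the integrals \eqref{eq PI integral}. Let $\mathsf H$ be a bilinear Hirota operator of KdV. Applying it to $\prod_i(1+c_i\mathcal V(x_i))\tau_{\mathrm K}$ and taking the coefficient of $\prod_ic_i$, we get
\[
\sum_I\mathsf H\Bigl(\prod_{i\in I}\mathcal V(x_i)\tau_{\mathrm K},\ \prod_{i\notin I}\mathcal V(x_i)\tau_{\mathrm K}\Bigr)=0.
\]
Integrating as in \eqref{eq PI integral}, we obtain the coefficient of $s^n$ in $\mathsf H(s^\nu\tau,s^\nu\tau)$. Hence the Hirota equations hold. Together with \eqref{eq vacuum}, this proves the formal statement.

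Now take a canonical ray. On our series $\partial_\lambda=\sum T_k\partial_k$. This follows from the argument for \eqref{eq parts} when $\nu$ is integral, and then holds in general by polynomiality. Put $u=(v,\partial_1v,\dots,\partial_1^{2m-1}v)$. The first equation of \eqref{eq string} expresses all higher derivatives of $v$ through $u$, with division only by $t_{2m+3}$. Hence $\partial_\lambda u$ and $\partial_\lambda\log\tau$ are polynomial in $u$ and $\lambda^{\pm1}$ along the ray. For the formal solution,
\[
\partial_1^iv=\sum_j\frac{h_j}{2p_j}\Bigl((2p_j)^{i+2}\xi_j+(-2p_j)^{i+2}\frac{\nu_j}{\xi_j}\Bigr)+O(\lambda^{-1}).
\]
The numbers $\pm2p_j$ are distinct and non-zero. By the Vandermonde determinant, the Jacobian with respect to $(\nu,\log\xi)$ is $\lambda^{-m}(c+O(\lambda^{-1/2}))$ with $c\in\C^*$. The only denominator is $D$. Thus Lemma \ref{lem appendix} applies with $\cK=\Z^m$, $\cA=\C^m$, and $\rho=\nu$. The immersion that it provides is open, since both spaces have dimension $2m$. Integrating $\partial_\lambda\log\tau$ from infinity gives the expansion of $\tau$.
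\end{proof}

\appendix
\section{Appendix}

Let $\phi\in\mathbb R^m$. Let $\rho(\nu)$ be an affine map of $\C^m$ whose linear part is real, symmetric, and positive definite. Let $\cG$ be the ring of series
\[
f=\sum_{n\in\Z^m,\ k\in\Z}f_{n,k}(\nu)\,\xi^n\lambda^{-k/2},\qquad f_{n,k}\in\C[\nu],
\]
whose support satisfies $k\geq\delta\sum n_j^2-\delta^{-1}$ for some $\delta>0$. We differentiate in $\lambda$ according to the substitution
\[
\xi_j=\sigma_j\lambda^{-\rho_j(\nu)}e^{\sqrt{-1}\phi_j\lambda}.
\]
Fix a sublattice $\cK\subset\Z^m$ and an affine space $\cA\subset\C^m$ parallel to $\cK\otimes\C$. We call $f$ \emph{homogeneous} if its exponents $n$ lie in one coset of $\cK$. We call it \emph{admissible} if, in addition, its restriction to $\cA$ is not zero. Let $\cG'$ be the ring obtained by inverting the admissible elements.

For a fraction $f$, let $f_M$ be obtained by deleting the terms with $k>M$ from its numerator and denominator. A function is \emph{asymptotic to} $f$ if, for each $L$, it differs from $f_M$ by $O(\lambda^{-L})$ for all large $M$.

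\begin{lemma}\label{lem appendix}
Let $U(u,\lambda)$ be a vector field on $\C^{2m}$ that is polynomial in $u$ and $\lambda^{\pm1}$. Suppose that $\hat u\in(\cG')^{2m}$ solves $\partial_\lambda u=U(u,\lambda)$, and that $\cJ=\partial\hat u/\partial(\nu,\log\xi)$ is invertible over $\cG'$. Then there is an open dense set $\cA^\circ\subset\cA$ such that, for $(\nu,\sigma)\in\cA^\circ\times(\C^*)^m$, exactly one solution $u$ is asymptotic to $\hat u$ as $\lambda\to+\infty$. The estimates are locally uniform. Locally in $(\nu,\sigma)$ and for large $\lambda$, the map $(\nu,\sigma)\mapsto u(\lambda)$ is a holomorphic immersion.
\end{lemma}

\begin{proof}
Let $f$ be admissible, and consider its terms that do not vanish identically on $\cA$. Such a term has size $\lambda^{-k/2-\re(n\cdot\rho(\nu))}$. By the support condition, for bounded $\nu$ only finitely many of these exponents exceed a given bound. Different terms have different exponents as functions on $\cA$. Indeed, if $n\neq n'$, then $n-n'\in\cK$, and $(n-n')\cdot\rho$ is not constant on $\cA$ by positivity. So, on an open dense subset of $\cA$, one term of $f$ strictly dominates and has a non-zero coefficient. Let $\cA^\circ$ be such a subset for all denominators of $\hat u$ and $\cJ^{\pm1}$. Any finite number of further admissible elements may be included.

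Fix a compact set of parameters. There is a constant $K$, independent of large $M$, such that $\hat u_M$, the matrix $\cJ_M=\partial\hat u_M/\partial(\nu,\log\xi)$, and $\cJ_M^{-1}$ are $O(\lambda^K)$. A term of index $k$ has size at most $\lambda^{-k/2+O(\sqrt k)}$. Hence any fixed polynomial relation among our series and their derivatives holds for the truncations up to $O(\lambda^{-M/3})$ when $M$ is large.

Differentiating the equation for $\hat u$ gives
\[
\partial_\lambda\cJ=U_u(\hat u,\lambda)\cJ+\lambda^{-1}\cJ\mathcal N,
\]
where the constant matrix $\mathcal N$ comes from the linear part of $\rho$. Substitute $u=\hat u_M+\cJ_My$. The equation becomes
\[
\partial_\lambda y=-\lambda^{-1}\mathcal Ny+U_0+U_1y+U_2(y).
\]
Here $U_0$ and $U_1$ are $O(\lambda^{K'-M/3})$. The polynomial $U_2$ has no terms of degree less than two, and its coefficients are $O(\lambda^{K'})$. The constant $K'\geq K$ does not depend on $M$.

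Choose $L>K'+1+2\|\mathcal N\|$, and then a large $M>3(L+K'+1)$. For large $\lambda_0$, integration of the right side from infinity is a contraction of the unit ball for the norm $\sup_{\lambda\geq\lambda_0}\lambda^L|y|$. Its fixed point gives a solution that is holomorphic in the parameters. A solution obtained from much larger $L$ and $M$ lies in the same ball once $\lambda_0$ is increased, so it coincides with the first one. Therefore $u$ is asymptotic to $\hat u$. The same argument gives uniqueness.

By Cauchy's inequalities, the estimates can be differentiated in $(\nu,\sigma)$. The derivative of $\hat u_M$ with respect to $(\nu,\log\sigma)$ is $\cJ_M$ times an injective matrix that has a left inverse of size $O(\log\lambda)$. Since $\cJ_M^{-1}=O(\lambda^K)$, the derivative of $u$ is injective for large $\lambda$.
\end{proof}

\end{document}
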